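# Noise does not restore uniqueness of Leray solutions to the three-dimensional Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the martingale problem for the stochastic Navier–Stokes equations on the three-dimensional torus is ill-posed in the Leray class, with no auxiliary force. One dense set of initial data gives non-uniqueness in law for every additive trace-class noise, and for every continuous multiplicative noise of linear growth in the energy space. Markov solutions are not unique. For the non-degenerate noises considered by Romito, they are strong Feller in $H^\alpha$ if and only if $\alpha\ge1/2$. The proof constructs two solutions with the same datum, each of which is stable under perturbations of the equation.

## 1. Introduction

Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^3$. Let $H$ be the space of divergence-free, mean-zero fields in $L^2(\mathbb T)$, let $H^\alpha_\sigma=H\cap H^\alpha$, and let $P$ be the Leray projection. We study
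$$du+\big(-\Delta u+P\operatorname{div}(u\otimes u)\big)dt=\Gamma(u)\,d\beta,\qquad u(0)=u_0\in H. \tag{1.1}$$
Here $\beta$ is a cylindrical Wiener process on a separable Hilbert space. The map $\Gamma$ is continuous from $H$ to the $H$-valued Hilbert–Schmidt operators, and $\|\Gamma(u)\|_{HS}\le C(1+\|u\|_2)$. Any other positive viscosity reduces to this case by rescaling $u$ and $t$.

A **Leray martingale solution** consists of a stochastic basis, a process $\beta$, and an adapted process $u$ with weakly continuous paths in $H$, subject to the following conditions. Put
$$z(t)=\int_0^te^{(t-\tau)\Delta}\Gamma(u)\,d\beta,\qquad v=u-z.$$
Almost surely, $v\in L^2_{\rm loc}([0,\infty);H^1)$ solves $\partial_tv-\Delta v+P\operatorname{div}(u\otimes u)=0$ with $v(0)=u_0$, and
$$\tfrac12\|v(t)\|_2^2+\int_{t'}^t\|\nabla v\|_2^2\le\tfrac12\|v(t')\|_2^2+\int_{t'}^t\langle (u\cdot\nabla)v,z\rangle \tag{1.2}$$
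for $t'=0$, for almost every $t'>0$, and for all $t\ge t'$.

For additive noise these are the energy martingale solutions of [R1, R2]. A **Markov solution** is a measurable family of laws of such solutions, one for each $u_0\in H$, with the Markov property at almost every time. It is **strong Feller in $H^\alpha_\sigma$** if, for every $t>0$, its transition operator $\mathcal P_t$ maps bounded measurable functions on $H$ to continuous functions on $H^\alpha_\sigma$.

### Previous results

Markov solutions were introduced by Da Prato–Debussche [DD] and Flandoli–Romito [FR] as an approach to well-posedness of the martingale problem. Romito [R1, Theorem 4.1] proved that every Markov solution is strong Feller in $H^\alpha_\sigma$ for all $\alpha>1/2$, provided that
$$\Gamma=\mathcal Q^{1/2},\quad\text{with }(-\Delta)^{3/4+\alpha_0}\mathcal Q^{1/2}\text{ an isomorphism of $H$ for some }\alpha_0>0. \tag{1.3}$$
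That paper leaves open both well-posedness and the range $\alpha\le1/2$.

Hofmanová, Zhu and Zhu proved non-uniqueness in law [HZZ1] and non-uniqueness of Markov families [HZZ2] by convex integration. Their solutions are not in the Leray class. Within the Leray class, Brué–Jin–Li–Zhang [BJLZ] and Hofmanová–Zhu–Zhu [HZZ3] proved non-uniqueness after adding a specially constructed force, following Albritton–Brué–Colombo [ABC].

For the deterministic unforced equation on $\mathbb R^3$, non-uniqueness of Leray solutions has computer-assisted proofs by Hou–Wang–Yang [HWY] and Cadiot–Ionescu–Jia–Palasek [CIJP]. There is an analytic proof by Hou–Qin–Song–Zhang [HQSZ], and [CIJP] reports another by Buckmaster–Coiculescu–Li.

To my knowledge, it has remained open whether noise restores uniqueness in law for (1.1) in the Leray class. We show that it does not.

### New results

**Theorem 1.** There is $u_*\in\bigcap_{\alpha<1/2}H^\alpha_\sigma$ with the following property. For every $\Gamma$ as above and every $u^\flat\in H\cap L^4$, equation (1.1) has two global Leray martingale solutions with datum $u_*+u^\flat$ whose laws are mutually singular on every interval $[0,t]$, $t>0$.

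If $\Gamma$ is constant, then on any stochastic basis there are also two adapted solutions with this datum, defined up to a positive stopping time. They satisfy (1.2) with equality, and almost surely they differ on every initial interval.

These data include a dense subset of $H^\alpha_\sigma$ for each $0\le\alpha<1/2$.

**Theorem 2.** Let $\Gamma=\mathcal Q^{1/2}$, with $\mathcal Q$ positive and of trace class.

1. No choice of a Leray martingale solution for each datum, Markov or not, is Feller in $H^\alpha_\sigma$ for any $0\le\alpha<1/2$. More precisely, there are arbitrarily small $t>0$ and bounded Lipschitz $\varphi:H\to\mathbb R$ such that $u_0\mapsto\mathbb E_{u_0}\varphi(u(t))$ is discontinuous at $u_*$ in all these spaces.
2. There are at least two Markov solutions.
3. Under (1.3), every Markov solution is strong Feller in $H^{1/2}_\sigma$. It is therefore strong Feller in $H^\alpha_\sigma$ if and only if $\alpha\ge1/2$.

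The non-uniqueness statements come from the following deterministic theorem, in which $g$ will contain the noise.

**Theorem 3.** There exist

- trigonometric polynomials $u_*^n\in H$ converging to some $u_*$ in $H^\alpha$ for every $\alpha<1/2$,
- a geometric sequence $t_k\downarrow0$,
- trigonometric polynomials $\psi_k\in H$ of norm one, real numbers $b_k$, and constants $c,C>0$,

with the following property. For every $C_0$ there is $m$ such that, if $g\in C([0,t_m];H\cap L^4)$, $\sup\|g\|_4\le C_0$ and $n\ge m$, then
$$u(t)=e^{t\Delta}u_*^n+g(t)-\int_0^te^{(t-\tau)\Delta}P\operatorname{div}(u\otimes u)\,d\tau \tag{1.4}$$
has a unique solution $u^n[g]\in C([0,t_m];L^4)$. It satisfies $\|u^n(t)\|_4\le Ct^{-1/8}$ and
$$(-1)^{n-k}\big(\langle u^n(t_k)-g(t_k),\psi_k\rangle-b_k\big)\ge c\,t_k^{1/4},\qquad m\le k\le n. \tag{1.5}$$
The even and odd subsequences converge in $C([0,t_m];H)\cap L^4_{t,x}$ to two distinct solutions $u^\pm[g]$ of (1.4) with $u_*$ in place of $u_*^n$.

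The datum $u_*$ lies in the critical space $B^{1/2}_{2,\infty}$. We make no claim about smooth data or about transport noise.

### The idea and its sources

The datum contains a strong shear flow and a tiny *seed* at each frequency $\lambda^k$. Each shear amplifies its seed and then decays. The quadratic stress of the amplified seed acts on the next larger scale as a point source. We choose the next seed to be the negative of that source.

An active level therefore switches the next level off, and an inactive level leaves it on. The two alternating patterns give two solutions. The transfer is quadratic, so an inactive level almost erases errors, and **both patterns are attracting**. They can thus be constructed forward in time, without anticipating the noise.

Alternation between even and odd scales is an idea of Palasek [P] and Coiculescu–Palasek [CP]. Amplification by an unstable viscous flow, followed by transfer through the integrated quadratic stress, is the mechanism of [HQSZ]. There the flows are Gaussian swirls, and solutions are selected by shooting for a later value. Our amplifier is the Meshalkin–Sinai instability [MS]. The new ingredient is the stable switch. The proof uses no earlier non-uniqueness theorem.

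## 2. Notation

The construction has one large parameter $S$, which is fixed in Section 6. Put
$$T=S^8,\qquad \delta=S^{-3},\qquad s(t)=Se^{-t}.$$
We write $X\lessapprox Y$ if, for every $\eta>0$, we have $X\le e^{\eta S}Y$ for all large $S$, uniformly in all other variables. Powers of $S$ are absorbed by this notation. We write $\tilde O(Y)$ for a quantity of size $\lessapprox Y$. Until $S$ is fixed, constants $c,C$ do not depend on it.

We work on $\mathbb T_N=(\mathbb R/2\pi N\mathbb Z)^3$ for integers $N$, with
$$\hat f(\xi)=\int fe^{-i\xi\cdot x}dx,\qquad \|f\|_2^2=(2\pi N)^{-3}\sum_{\xi\in N^{-1}\mathbb Z^3}|\hat f(\xi)|^2,\qquad \|f\|_\sharp=(2\pi N)^{-3}\sum_\xi|\hat f(\xi)|.$$
Multiplication by $f$ has norm at most $\|f\|_\sharp$, both on $L^2$ and for the norm $\sup|\hat w|$. All estimates are uniform in $N$, including the embedding $H^{3/4}\subset L^4$. The *spectrum* of a function is its Fourier support. We use $D=-i\nabla$ and $(\operatorname{div}F)_i=\partial_jF_{ij}$. The symbol of $P\operatorname{div}$ is Lipschitz.

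Set $\mathcal L_Uw=P\operatorname{div}(U\otimes w+w\otimes U)$. Let $\Phi_U(t,t')$ be the propagator of $\partial_tw-\Delta w+\mathcal L_Uw=0$ on arbitrary vector fields. If $U$ has spectrum in $\{|\xi|\le3\}$ and $\|U\|_\sharp\le CS$, then
$$\|\Phi_U(t,t')\|_{H^r\to H^{r'}}\le C(t-t')^{-(r'-r)/2},\qquad -3\le r\le r'\le3,\quad 0<t-t'\le\delta. \tag{2.1}$$
Indeed, $\mathcal L_U:H^r\to H^{r-1}$ has norm $O(S)$ and $S\sqrt\delta\to0$. Duhamel's formula gives (2.1) for $r'-r<1$, and composition gives the other cases.

Finally, fix an even Lipschitz function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$.

## 3. The amplifier

Let $y=x_2+\theta$ and $V=s(t)\sin y\,e_1$. For a real traceless symmetric matrix $M$, define the real divergence-free *seed* $\Sigma(M)$ by
$$\widehat{\Sigma(M)}(\xi)=i\chi(|\xi|/K)\,P(\xi)M\xi .$$

**Proposition 4.** There are constants $0<\gamma'<\gamma$ such that the following hold for large $S$ and all $N,K\ge S$. Put $A=e^{\gamma S}$ and $a(t)=\exp(\gamma\int_0^ts)\in[1,A]$.

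(a) For $b\in[0,1]$ and $0\le t'\le t\le T$, we have $\|\Phi_{bV}(t,t')\|_{L^2\to L^2}\lessapprox a(t)/a(t')$.

(b) Every divergence-free solution $w(t)=\Phi_V(t,0)w(0)$ satisfies
$$\int_0^T\|w_3\|_2^2\le\frac12\int_0^T\|w_2\|_2^2+e^{2\gamma'S}\|w(0)\|_{H^2}^2 .$$

(c) For every $M$ there is $\theta$ such that $W(t)=\Phi_V(t,0)\Sigma(M)$ satisfies $\int_0^T\|W_2\|_2^2\gtrapprox A^2|M|^2$.

**Proof.** In Steps 1–4 we write $s$ for $bs$.

*Step 1: fibres.* For divergence-free fields the equation is
$$\partial_tw+s\sin y\,\partial_1w+s\cos y\,w_2e_1+\nabla p=\Delta w,$$
$$-\Delta p=2s\cos y\,\partial_1w_2=2s\,\partial_1\operatorname{div}(w\sin y).$$
It splits into orthogonal fibres $w=\sum_{j\in\mathbb Z}w^je^{i(\xi\cdot x+jy)}$, where we may take $|\xi_2|\le1/2$. Write $\xi^j=\xi+je_2$ and $\kappa^2=\xi_1^2+\xi_3^2$, and let $|w|$ be the $\ell^2$ norm on a fibre. Energy estimates give
$$\tfrac d{dt}|w|\le s|w_2|-\kappa^2|w|,\qquad \tfrac d{dt}|w_2|\le2|\xi_1|s|w|. \tag{3.1}$$

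For $\xi_1\ne0$, put $\rho_j=1-|\xi^j|^{-2}$. The function $q=\Delta w_2$ solves the Orr–Sommerfeld equation $\partial_tq+s\sin y\,\partial_1(q+w_2)=\Delta q$, that is,
$$\dot q^j=s(L_\xi q)^j-|\xi^j|^2q^j,\qquad (L_\xi q)^j=\tfrac{\xi_1}2\big(\rho_{j+1}q^{j+1}-\rho_{j-1}q^{j-1}\big). \tag{3.2}$$
In particular,
$$\tfrac d{dt}\sum_j\rho_j|q^j|^2=-2\sum_j(|\xi^j|^2-1)|q^j|^2. \tag{3.3}$$
The operator $L_\xi$ is a compact perturbation of a bounded skew-adjoint operator. Off the imaginary axis, its spectrum therefore consists of isolated eigenvalues of finite multiplicity. Let $\gamma(\xi)\ge0$ be the largest real part of a point of its spectrum.

*Step 2: an unstable eigenvalue.* Take $\xi=(1/2,0,0)$, so that $\rho_0=-3$ and $1/5\le\rho_j<1$ for $j\neq0$. Let $L_+$ be the compression of $L_\xi$ to $j\ge1$. It is real and skew-adjoint for the inner product with weights $\rho_j$.

Seek an eigenvector with eigenvalue $\mu>0$, $q^0=1$ and $q^{-j}=(-1)^jq^j$. With $\mathbf e_j$ the coordinate vectors, the equations become
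$$(q^j)_{j\ge1}=\tfrac34(\mu-L_+)^{-1}\mathbf e_1,\qquad \mu=\tfrac12\rho_1q^1.$$
By the spectral theorem, they reduce to
$$1=\frac{3\rho_1}8\int\frac{d\nu(x)}{\mu^2+x^2},$$
where $\nu$ is a probability measure with second moment $\rho_1\rho_2/16$. The right side tends to $0$ as $\mu\to\infty$. By Jensen's inequality, its lower limit as $\mu\to0$ is at least $6/\rho_2>1$. Hence there is an eigenvalue $\gamma_0>0$.

Define
$$c_0=\min(1/2,\gamma_0^2/8),\qquad \mathcal K=\{|\xi_1|\ge c_0,\ \kappa\le2,\ |\xi_2|\le1/2\},\qquad \gamma=\sup_{\mathcal K}\gamma(\xi)\in[\gamma_0,\infty).$$
We have Squire's relation $L_\xi=(\xi_1/\kappa)L_{(\kappa,\xi_2,0)}$. Also, conjugation by $(-1)^j$ changes the sign of $L_\xi$. Hence
$$\gamma(\xi)\le\gamma\sqrt{1-\xi_3^2/4}\qquad\text{on }\mathcal K. \tag{3.4}$$

*Step 3: a Lyapunov form.* Fix $\bar\xi\in\mathcal K$, and fix $\mu>0$ which is not the real part of an eigenvalue of $L=L_{\bar\xi}$. We claim that there is a self-adjoint $B$, with $B+I$ a finite matrix, such that solutions of (3.2) with $\xi$ near $\bar\xi$ satisfy
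$$\tfrac d{dt}\langle Bq,q\rangle\ge2\mu s\langle Bq,q\rangle+\big(\tfrac12\mu s-C\big)|q|^2. \tag{3.5}$$
If $\mu>\gamma(\bar\xi)$, then $B\le-cI$. If $\mu<\gamma(\bar\xi)$, then $\langle Bq,q\rangle>0$ for some finitely supported $q$.

Let $\Pi_\pm$ be the spectral projections of $L$ to the right and left of the line $\operatorname{Re}=\mu$. Define
$$\langle B_0q,q\rangle=2\mu\int_0^\infty\Big(|e^{-t(L-\mu)}\Pi_+q|^2-|e^{t(L-\mu)}\Pi_-q|^2\Big)dt .$$
Then
$$2\operatorname{Re}\langle B_0(L-\mu)q,q\rangle=2\mu(|\Pi_+q|^2+|\Pi_-q|^2)\ge\mu|q|^2,$$
and $B_0$ has the stated sign properties. The projection $\Pi_+$ has finite rank, and $e^{tL}$ is unitary modulo compact operators. So $B_0+I$ is compact.

Approximate $B_0+I$ in norm by a finite matrix $B+I$. The sign properties persist. The last inequality also persists, with $\mu/2$ on the right, for all $L_\xi$ with $\xi$ near $\bar\xi$. The viscous term of (3.2) contributes a nonnegative amount through $-I$, and at least $-C|q|^2$ through $B+I$. This proves the claim.

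*Step 4: proof of (a).* Let $\mu>\gamma(\bar\xi)$. Use (3.5) while $s\ge s_0:=2C/\mu$. Afterwards use $\frac d{dt}|q|\le\|L_\xi\|s|q|$, noting that the remaining integral of $s$ is at most $s_0$. This gives
$$|q(t)|\le Ce^{\mu\int_{t'}^ts}|q(t')|$$
near $\bar\xi$. For $\kappa\ge2$ the same bound follows from (3.3). The first inequality in (3.1) then yields, when $|\xi_1|\ge c_0$,
$$|w(t)|\le C_\mu e^{\mu\int_{t'}^ts}\big(|w(t')|+|q(t')|\big). \tag{3.6}$$
For $|\xi_1|\le c_0$, (3.1) shows that $|w_2|+\sqrt{2c_0}\,|w|$ grows at rate at most $\sqrt{2c_0}\,s\le\gamma s/2$.

Thus (3.6) holds uniformly outside $\mathcal K$ with $\mu=\gamma/2$. It also holds uniformly on any compact subset of $\mathcal K$ on which $\gamma(\xi)<\mu$.

Taking any $\mu>\gamma$ gives (a) as a bound from $H^2$ to $L^2$ on divergence-free fields, and (2.1) removes the loss of derivatives. For a general field, $(I-P)w$ solves the heat equation. It forces $Pw$ by a term whose $L^1_tL^2_x$ norm is $\lessapprox\|w(t')\|_2$. This proves (a).

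*Step 5: proof of (b).* Let $\xi\in\mathcal K$. Solutions then decay exponentially as $t\to\infty$. Cover $\mathcal K$ by finitely many neighbourhoods from Step 3, each with some $\mu<\gamma/2$. Since $\dot s=-s$,
$$\tfrac d{dt}\big(e^{2\mu s}\langle Bq,q\rangle\big)\ge e^{2\mu s}(\tfrac12\mu s-C)|q|^2\ge(s^2-C')|q|^2 .$$
Also, (3.3) and the inequality $x-1\ge1-8x^{-2}$ for $x>0$ give
$$\int_0^\infty|q|^2\le8\int_0^\infty|w_2|^2+|q(0)|^2.$$
Together these imply
$$\int_0^\infty s^2|q|^2\le C\int_0^\infty|w_2|^2+Ce^{\gamma S}|q(0)|^2 .$$

The pressure formula gives $\frac d{dt}|w_3|\le-c_0^2|w_3|+C|\xi_3|s|q|$. By (3.1), $\int_T^\infty|w|^2\le|w(0)|^2$ for large $S$. Therefore
$$\int_0^T|w_3|^2\le C_1\xi_3^2\int_0^T|w_2|^2+Ce^{\gamma S}\big(|w(0)|^2+|q(0)|^2\big).$$
This suffices on the fibres in $\mathcal K$ with $C_1\xi_3^2\le1/2$. On all other fibres, (3.4) shows that (3.6) holds with one fixed $\mu\in[\gamma/2,\gamma)$. Choose $\gamma'\in(\mu,\gamma)$ and sum over fibres.

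*Step 6: proof of (c).* Take $\mu<\gamma$ arbitrarily close to $\gamma$, and $\bar\xi$ with $\gamma(\bar\xi)>\mu$, such that Step 3 applies on a small ball $O$ about $\bar\xi$. Start (3.2) from a finitely supported $q$ with $\langle Bq,q\rangle=1$. While $s_0\le s\le2s_0$, (3.5) gives
$$ce^{2\mu S}\le\langle Bq,q\rangle\le\langle(B+I)q,q\rangle\le C|w_2|^2 .$$
Let $I_j(\xi)$ be the value of $\int_0^T|w_2|^2$ when $w_2(0)=\mathbf e_j$. By linearity there is a fixed $J$ with $\sum_{|j|\le J}I_j(\xi)\ge ce^{2\mu S}$ on $O$.

The phase $\theta$ enters the fibre equations only through a factor $e^{-ij\theta}$ in the $j$-th initial coefficient. Averaging over $\theta$ thus removes all cross terms. For large $K$, the average of $\int_0^T\|W_2\|_2^2$ is at least
$$ce^{2\mu S}N^{-3}\sum_{\xi\in O\cap N^{-1}\mathbb Z^3}\ \min_{|j|\le J}\big|(P(\xi^j)M\xi^j)_2\big|^2 .$$

For $M\neq0$, the rational function $(P(\xi)M\xi)_2$ is not identically zero. Otherwise $|\xi|^2$ would divide $\xi\cdot M\xi$, and the traceless matrix $M$ would be a multiple of the identity. So the minimum is positive almost everywhere. The Riemann sums converge, uniformly on $|M|=1$, to a positive continuous function of $M$. This proves (c). ∎

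## 4. The initial datum

Set
$$K=\lfloor e^{\vartheta S}\rfloor,\qquad R=K^{20},\qquad\lambda=K^{200},\qquad\sigma=\lambda^3A^{-2},\qquad\varepsilon=e^{-S^2}.$$
Here $\vartheta>0$ is fixed so small that $\lambda^{100}\le A$ and $K^5\le e^{(\gamma-\gamma')S}$. Every negative power of $K$ beats the losses in $\lessapprox$. Every positive power of $\varepsilon$ is eventually smaller than every negative power of $A$.

*Level $k$* lives on $\mathbb T_{N_k}$, where $N_k=\lambda^k$. Level $0$ is the physical torus.

### 4.1 Seeds

We have $\|\Sigma(M)\|_{H^{-3}}\le C|M|$, and $\|\Sigma(M)\|_{H^r}\le CK^{5/2+r}|M|$ for $0\le r\le3$. By (2.1) and Proposition 4(a), $W=\Phi_V(\cdot,0)\Sigma(M)$ satisfies, on $[0,T]$,
$$\|W(t)\|_{H^1}\lessapprox(a(t)+K^{7/2})|M|\lessapprox\min\big(A,K^4a(t)\big)|M|. \tag{4.1}$$
For every lattice frequency $|\eta|\le1$,
$$\|(e^{i\eta\cdot x}-1)W(t)\|_2\lessapprox|\eta|K^4a(t)|M|. \tag{4.2}$$
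Indeed, this field solves the same linear equation with a commutator forcing of norm at most $CS|\eta|\|W\|_{H^1}$. Its initial norm is at most $C|\eta|K^{3/2}|M|$, because $\widehat{\Sigma(M)}$ has Lipschitz constant $C|M|$. Now apply Proposition 4(a).

Let $\Pi=I-e_2\otimes e_2$. For a symmetric tensor $F$ put
$$\mathfrak r(F)=\tfrac12s\cos y\,\big(e_1\otimes\Pi Fe_2+\Pi Fe_2\otimes e_1\big).$$
For $k\ge1$, let $Q_k(M,\theta)$ be the traceless part of
$$\int_0^T\!\!\int_{\mathbb T_{N_k}}\big(W\otimes W+\mathfrak r(W\otimes W)\big)\,dx\,dt .$$
It is continuous in $(M,\theta)$ and quadratic in $M$. Moreover,
$$(Q_k)_{22}-(Q_k)_{33}=\int_0^T\big(\|W_2\|_2^2-\|W_3\|_2^2\big)dt.$$

For this datum, the last term in Proposition 4(b) is at most $CA^2|M|^2/K$. So (b), (c) and (4.1) give a number $1\le\Lambda\lessapprox1$, independent of $k$, with the following property. For every unit $M$, we have $|Q_k(M,\theta)|\le\Lambda A^2$ for all $\theta$, and $|Q_k(M,\theta)|\ge A^2/\Lambda$ for some $\theta$.

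Start at level $n$ with any unit matrix. Choose such a $\theta$, normalize $Q_n$, and repeat at levels $n-1,\dots,1$. A diagonal limit as $n\to\infty$ gives unit matrices $\bar M_k$, phases $\theta_k$ and numbers $q_k\in[\Lambda^{-1},\Lambda]$ with
$$Q_k(\bar M_k,\theta_k)=q_kA^2\bar M_{k-1}\qquad(k\ge2).$$
Put $\mu_1=1$ and $\mu_k=(\mu_{k-1}/q_k)^{1/2}$, so that $\mu_k\in[\Lambda^{-1},\Lambda]$. Then $M_k=\sigma\mu_k\bar M_k$ satisfies
$$M_{k-1}=\lambda^{-3}Q_k(M_k,\theta_k),\qquad\sigma\lessapprox|M_k|\lessapprox\sigma. \tag{4.3}$$
Let $\Sigma_k=\Sigma(M_k)$ on $\mathbb T_{N_k}$. From now on, at level $k$, the symbols $y,V,W$ refer to $(M_k,\theta_k)$.

### 4.2 Localized shear flows

On $\mathbb R/2\pi N\mathbb Z$, let
$$\zeta_\ell(x)=\Big|J^{-1}\sum_{j=0}^{J-1}e^{ijx/N}\Big|^2,\qquad J=\lceil N/\ell\rceil .$$
This Fejér kernel takes values in $[0,1]$ and has integral at most $2\pi\ell$. It is a convex combination of characters with frequencies at most $1/\ell$ in absolute value.

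At level $k$ put
$$\zeta=\zeta_{1/\varepsilon}(x_1)\zeta_R(x_2)\zeta_R(x_3),\qquad f=Se^{t\Delta}(\zeta\sin y),$$
$$d'=\int_t^\infty P\partial_1(f^2e_1)\,d\tau,\qquad d=d'-(\partial_1\partial_2^{-1}f)e_2,\qquad U_k=fe_1+d .$$
Then $U_k$ is divergence-free, has mean zero, and satisfies
$$\partial_tU_k-\Delta U_k+P\operatorname{div}(f^2e_1\otimes e_1)=-\Delta d'. \tag{4.4}$$

The spectrum of $f$ lies in $|\xi_1|\le\varepsilon$, within $2/R$ of $\pm e_2$. Hence $\|f-s\zeta\sin y\|_\sharp\le CS/R$. Up to a common factor $CS^2e^{-t/2}$, we also have the bounds
$$\|f\|_\sharp\le1,\quad\|f\|_2\le R\varepsilon^{-1/2},\quad\|d\|_\sharp+\|d'\|_\sharp\le\varepsilon,\quad\|d\|_2+\|d'\|_2\le R\varepsilon^{1/2}. \tag{4.5}$$
By interpolation, $\|f\|_4\le R^{1/2}\varepsilon^{-1/4}$ and $\|d\|_4\le R^{1/2}\varepsilon^{3/4}$, up to the same factor.

Define on $\mathbb T$
$$u_*^n(x)=\sum_{k=1}^nN_k\big(U_k(0)+\Sigma_k\big)(N_kx),\qquad u_*=\lim_{n\to\infty} u_*^n .$$
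For $0\le\alpha\le1$, the $k$-th term has $H^\alpha$ norm at most $C(S)N_k^{\alpha-1/2}$. So the series converges in $H^\alpha$ for $\alpha<1/2$, and $u_*\in(L^2,H^1)_{1/2,\infty}=B^{1/2}_{2,\infty}$.

### 4.3 The equation in one time window

Let $t_k=TN_k^{-2}$ and fix $k\ge2$. A field $v$ of level $k-i$ appears at level $k$ as
$$v^{[i]}(t,x)=\lambda^{-i}v(\lambda^{-2i}t,\lambda^{-i}x).$$
This is the Navier–Stokes scaling. It multiplies $L^p$ norms by $\lambda^{(3/p-1)i}$ and $\|\cdot\|_\sharp$ by $\lambda^{-i}$.

The physical window $[t_{k+1},t_k]$ becomes $[t_{\rm in},T]$, with $t_{\rm in}=T\lambda^{-2}$. We also allow $t_{\rm in}=0$. We keep the names $u,g$ for the rescaled physical fields, and assume
$$\sup_{t\le T}\|g(t)\|_4\le\varepsilon. \tag{4.6}$$
In the setting of Theorem 3, this holds as soon as $C_0N_k^{-1/4}\le\varepsilon$.

Put
$$\bar U=\sum_{i=0}^{k-1}U_{k-i}^{[i]}=\bar fe_1+\bar d,\qquad h=\sum_{i=1}^{k-1}(e^{t\Delta}\Sigma_{k-i})^{[i]},\qquad G=h+g,$$
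where $\bar f$ and $\bar d$ are the sums of the rescaled $f$ and $d$. The spectrum of $\bar U$ lies in $\{|\xi|\le3,\ |\xi_1|\le2\varepsilon\}$, and (4.5) gives
$$\|\bar U-\zeta V\|_\sharp\le CS/R,\qquad\|\bar d\|_\sharp+\|\partial_1\bar U\|_\sharp+\|\partial_1\bar U\|_2\le\varepsilon^{1/3}. \tag{4.7}$$

**Lemma 5.** Write $u=\bar U+G+w$. The equation $(\partial_t-\Delta)(u-g)+P\operatorname{div}(u\otimes u)=0$ becomes
$$\partial_tw-\Delta w+\mathcal L_{\bar U}w=-P\operatorname{div}\big(E+G\otimes w+w\otimes G+w\otimes w\big), \tag{4.8}$$
where $E$ does not depend on $w$, $\|E\|_2\le\sigma/K$, and $\|G\|_4\le\lambda\sigma$.

**Proof.** By (4.4), the Navier–Stokes residual of $\bar U$ is $P\operatorname{div}E_0$, where $E_0$ has three kinds of terms:

- the gradients of the rescaled $-d'$;
- the products in $\bar U\otimes\bar U$ that contain $\bar d$;
- the cross terms $2\partial_1\partial_2^{-1}(f^{[i]}f^{[i']})\,e_1\otimes e_2$, for $i<i'$.

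On the spectrum of a cross term, $|\xi_1/\xi_2|\le4\varepsilon$. Rescaling multiplies $L^4$ norms by $\lambda^{-i/4}$, and $L^2$ norms of gradients by $\lambda^{-i/2}$. Summing gives $\|E_0\|_2\le CS^4R\varepsilon^{1/2}$.

We have $E=E_0+\bar U\otimes G+G\otimes\bar U+G\otimes G$ and $\|h\|_4\lessapprox K^4\sigma$. By Hölder's inequality and (4.6), all terms except those containing $\bar fh$ are much smaller than $\sigma/K$.

It remains to bound the product of $f^{[i]}$ with the $i'$-th term of $h$. If $i>i'$, the $L^\infty\times L^2$ estimate gives $\lessapprox\lambda^{-i+i'/2}K^4\sigma$. If $i\le i'$, use
$$L^\infty_{x_1}L^2_{x_2,x_3}\times L^2_{x_1}L^\infty_{x_2,x_3}.$$
The first norm is scale invariant and at most $CSR$. The second is $\lessapprox\lambda^{-i'/2}K^4\sigma$ by Bernstein's inequality. Since $i'\ge1$, the sum of all these products is $\lessapprox RK^4\lambda^{-1/2}\sigma=K^{-76}\sigma$. ∎

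## 5. Linear estimates in one window

Let $\Phi$ be the restriction of $\Phi_{\bar U}$ to divergence-free, mean-zero fields. Define
$$\mathcal DF(t)=-\int_{t_{\rm in}}^t\Phi(t,\tau)P\operatorname{div}F(\tau)\,d\tau,\qquad[F]=\sup_t\big(\|F\|_1+\|F\|_2\big),\qquad X=\chi(D_1/\delta).$$
The next lemma says that localizing the shear does not increase the amplification. It also says that modes with small $\xi_1$ are hardly amplified, and that the amplified modes have decayed by time $T$.

**Lemma 6.** For $0\le t'\le t\le T$:

(i) $\|\Phi(t,t')\|_{L^2\to L^2}\lessapprox a(t)/a(t')$.

(ii) $\|X\Phi(t,t')\|_{L^2\to L^2}\lessapprox1$, and $\sup_{t,\xi}|\widehat{X\mathcal DF}|\lessapprox[F]$.

(iii) $\|\Phi(t,t')\|_{L^2\to L^2}\lessapprox1$ if $t\ge T-1$.

**Proof.** (i) The interval $[0,T]$ splits into a bounded number of intervals on which $\int s\le\log K$. It suffices to treat one of them. Let $w=\Phi(\cdot,t')w(t')$. Since $\|\nabla\bar U\|_\infty\le s+CS/R$, the energy estimate gives $\int\|w\|_{H^1}\lessapprox K\|w(t')\|_2$ on that interval.

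Take $\psi$ supported in a ball of radius $K^{10}$ about the origin, with $\|\psi\|_2=1$ and $\|\nabla\psi\|_2+\|\Delta\psi\|_2\le CK^{-10}$. Put $\psi_{x'}=\psi(\cdot-x')$. Then $(\partial_t-\Delta+\mathcal L_{\zeta(x')V})(\psi_{x'}w)=r_{x'}$, where
$$r_{x'}=-2\nabla\psi_{x'}\cdot\nabla w-(\Delta\psi_{x'})w+[P\operatorname{div},\psi_{x'}](\bar U\otimes w+w\otimes\bar U)+\mathcal L_{\zeta(x')V-\bar U}(\psi_{x'}w).$$

For a Lipschitz symbol $p$, Plancherel's theorem in $x$ and $x'$ gives
$$\int\|[p(D),\psi_{x'}]F\|_2^2\,dx'\le\operatorname{Lip}(p)^2\|\nabla\psi\|_2^2\|F\|_2^2 .$$
On the support of $\psi_{x'}$, the field $\zeta(x')V-\bar U$ and its gradient are $O(SK^{10}/R)$. Therefore
$$\Big(\int\|r_{x'}\|_2^2\,dx'\Big)^{1/2}\le CSK^{-10}\|w\|_{H^1}.$$
Apply Duhamel's formula and Proposition 4(a) with $b=\zeta(x')$, and take the $L^2$ norm in $x'$. This proves (i).

(ii) For the first assertion take $w=\Phi(\cdot,t')w(t')$ and $\|\cdot\|=\|\cdot\|_2$. For the second take $w=\mathcal DF$, $t'=t_{\rm in}$ and $\|v\|=\sup|\hat v|$.

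In either case $v=Xw$ solves $(\partial_t-\Delta+\mathcal L_{\bar U})v=-P\operatorname{div}(XF+F')$, with $F=0$ in the first case. Here $F'$ comes from the commutator of $X$ with $\bar U$. By (4.7), $\|F'\|\le\varepsilon^{1/4}\|w\|_2$ in both norms. By (i) and (2.1), the quantity
$$Y_0=\|v(t')\|+\sqrt T\sup\|XF+F'\|$$
is therefore $\lessapprox\|w(t')\|_2$ in the first case and $\lessapprox[F]$ in the second.

We have $\mathcal L_{\bar fe_1}v=P\big(e_1\operatorname{div}(\bar fv)+\partial_1(\bar fv)\big)$ and $P(\xi)e_1=e_1-\xi_1\xi/|\xi|^2$. Also $|\xi_1|\le3\delta$ on the spectrum of $\bar fv$. So the Fourier transform of this term is
$$ie_1\big(\xi_2\widehat{\bar fv_2}+\xi_3\widehat{\bar fv_3}\big)+O\big(\delta|\widehat{\bar fv}|\big).$$
Moreover, $\int_0^t(1+(t-\tau)^{-1/2})\|\bar f(\tau)\|_\sharp\,d\tau\le CS$.

Let $Y=\sup\|v\|$ and $Y_\perp=\sup\|(v_2,v_3)\|$. Duhamel's formula for the heat equation, with (4.7) for the term containing $\bar d$, gives
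$$Y_\perp\le CY_0+C\delta SY,\qquad Y\le CY_0+CSY_\perp+C\delta SY .$$
Since $\delta S^2\to0$, we obtain $Y\le CSY_0$.

(iii) Let $w=\Phi(\cdot,t')w(t')$. The field $v=(1-X)w$ has spectrum in $|\xi_1|\ge\delta$, so
$$\tfrac d{dt}\|v\|_2^2\le(2\|\nabla\bar U\|_\infty-\delta^2)\|v\|_2^2+\varepsilon^{1/2}\|w\|_2^2 .$$
For $t\ge T-1$ and any $\tau\le t$, the integral of the coefficient over $[\tau,t]$ is at most $1$. For $\tau\le T/2$ this follows from $\delta^2T=S^2$. For $\tau\ge T/2$ it follows from the decay of $s$. Gronwall's inequality, (i) and (ii) finish the proof. ∎

Combining Lemma 6(i) with (2.1) gives
$$\|\Phi(t,t_{\rm in})w^{\rm in}\|_{H^{3/4}}\lessapprox a(t)\|w^{\rm in}\|_{H^{-3}}+\|w^{\rm in}\|_{H^{3/4}}, \tag{5.1}$$
$$\|\mathcal DF(t)\|_{H^{3/4}}\lessapprox a(t)\sup_\tau\frac{\|F(\tau)\|_2}{a(\tau)}. \tag{5.2}$$
The time singularity arising in (5.2) is $(t-\tau)^{-7/8}$, which is integrable.

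Since $\zeta$ is a convex combination of characters, (4.1), (4.2) and (4.7) give $\|(\bar U-V)\otimes W\|_2\lessapprox K^{-16}a(t)\sigma$. The equation for $W$ and (2.1) give $\|W(t_{\rm in})-\Sigma_k\|_{H^1}\lessapprox t_{\rm in}K^{11/2}\sigma$. Hence
$$\sup_t\|\Phi(t,t_{\rm in})\Sigma_k-W(t)\|_{H^{3/4}}\lessapprox A\sigma/K. \tag{5.3}$$

We pass from level $k$ to level $k-1$ by $\mathcal Rv(x)=\lambda v(\lambda x)$. Thus
$$\widehat{\mathcal Rv}(\xi)=\lambda^{-2}\hat v(\xi/\lambda),\qquad\|\mathcal Rv\|_{\dot H^r}=\lambda^{r-1/2}\|v\|_{\dot H^r}.$$
At each level we use the norms
$$\|v\|_\circ=\big\||D|^{-1}(1-\Delta)^{-1}v\big\|_2,\qquad\|v\|_*=\|v\|_\circ+\lambda^{-4}\|v\|_{H^{3/4}} .$$
Note that $\|v\|_{H^{-3}}\le\|v\|_\circ$, and that $|\hat v|\le|\xi|$ implies $\|v\|_\circ\le C$. Both $\|\Sigma_k\|_\circ$ and $\|\Sigma_k\|_*$ are comparable to $|M_k|$.

**Lemma 7.** We have
$$\big\|\mathcal R\big(\Phi(T,t_{\rm in})w^{\rm in}+\mathcal DF(T)\big)\big\|_*\lessapprox\lambda^{-3/2}\big(\|w^{\rm in}\|_*+\sup\|F\|_2\big), \tag{5.4}$$
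$$\|\mathcal R\mathcal DF(T)\|_*\lessapprox\lambda^{-3}[F], \tag{5.5}$$
$$\|\mathcal R\mathcal D(W\otimes W)(T)+\Sigma_{k-1}\|_*\lessapprox K^{-1/2}\sigma. \tag{5.6}$$

**Proof.** Let $w=\Phi(\cdot,t_{\rm in})w^{\rm in}+\mathcal DF$ and $\mathbb F=F+\bar U\otimes w+w\otimes\bar U$. Then
$$\partial_t\hat w=-|\xi|^2\hat w-iP(\xi)\hat{\mathbb F}\xi. \tag{5.7}$$
For $|\xi_1|\le\delta/2$, we may replace $w$ by $Xw$ in $\hat{\mathbb F}(\xi)$.

*Proof of (5.4).* Put $Y=\|w^{\rm in}\|_\circ+\sup\|F\|_2$. Lemma 6(ii), (iii) and (2.1) give
$$\|w(T)\|_{H^{3/4}}+\sup\|Xw\|_{H^{-3}}\lessapprox Y.$$
Use (5.7) for $|\xi|\le\delta/2$, and the $L^2$ bound for the other frequencies. This gives $\|w(T)\|_{\dot H^{-1}}\lessapprox Y$. Rescaling proves (5.4).

*Proof of (5.5).* Now $w^{\rm in}=0$. By Lemma 6(ii),
$$|\hat w(t,\xi)|+|\hat{\mathbb F}(t,\xi)|\lessapprox[F]\qquad\text{for }|\xi_1|\le\delta/2. \tag{5.8}$$
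So for $|\xi|\le1/R$,
$$\hat w(T,\xi)=-iP(\xi)\Big(\int_{t_{\rm in}}^T\hat{\mathbb F}(t,\xi)\,dt\Big)\xi+\tilde O\big(|\xi|[F]/R\big). \tag{5.9}$$
After rescaling, these frequencies contribute $\lessapprox\lambda^{-3}[F]$ to $\|\cdot\|_\circ$. The other frequencies and the $H^{3/4}$ part of $\|\cdot\|_*$ contribute at most
$$C\big(R^3\lambda^{-7/2}+\lambda^{-15/4}\big)\|w(T)\|_{H^{3/4}}\lessapprox K^{-40}\lambda^{-3}[F]. \tag{5.10}$$

*Proof of (5.6).* Take $F=W\otimes W$, so that $[F]\lessapprox A^2\sigma^2=\lambda^3\sigma$. We compute the integral in (5.9). Fix $|\xi|\le1/R$ and put
$$\omega=\zeta\sin y\,e^{-i\xi\cdot x},\qquad \mathfrak m(t)=s(t)\int\omega\,w\,dx.$$
By (4.7) and (5.8),
$$\hat{\mathbb F}(\xi)=\hat F(\xi)+e_1\otimes\mathfrak m+\mathfrak m\otimes e_1+\tilde O([F]/R).$$

The spectrum of $\omega$ lies within $3/R$ of $\pm e_2$, and there $P=\Pi+O(1/R)$. Up to errors $O(1/R)$ in $\|\cdot\|_\sharp$, we have $\Delta\omega=-\omega$ and $\nabla\omega=\zeta\cos y\,e^{-i\xi\cdot x}e_2$. Testing the equation against $s\omega$ and using (5.8) gives
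$$\dot{\mathfrak m}+2\mathfrak m=s\int\zeta\cos y\,e^{-i\xi\cdot x}\big(\Pi Fe_2+s\zeta\sin y\,w_2e_1\big)dx+\tilde O([F]/R).$$
The term containing $w_2$ involves only frequencies within $5/R$ of $\pm2e_2$. At these frequencies incompressibility gives $|\hat w_2|\le C|\hat w|/R$. This term is therefore part of the error.

Integrate in time, using $\mathfrak m(t_{\rm in})=0$ and $|\mathfrak m(T)|\lessapprox e^{-T}[F]$. We find
$$\int_{t_{\rm in}}^T\hat{\mathbb F}\,dt=\int_{t_{\rm in}}^T\!\!\int e^{-i\xi\cdot x}\big(F+\zeta\,\mathfrak r(F)\big)dx\,dt+\tilde O([F]/R).$$
By (4.1) and (4.2), replacing $e^{-i\xi\cdot x}$ and $\zeta$ by $1$, and $t_{\rm in}$ by $0$, costs $\tilde O(K^{-16}\lambda^3\sigma)$. Multiples of the identity do not contribute to (5.9), since $P(\xi)\xi=0$. Thus (4.3) gives
$$\widehat{\mathcal Rw(T)}(\xi)=-iP(\xi)M_{k-1}\xi+\tilde O(K^{-16}\sigma|\xi|),\qquad|\xi|\le\lambda/R .$$

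The seed $\Sigma_{k-1}$ cancels the main term on $|\xi|\le K$. The rest of the main term has $\|\cdot\|_\circ$ norm
$$\lessapprox\sigma\Big(\int_{|\xi|\ge K}|\xi|^{-4}d\xi\Big)^{1/2}\le C\sigma K^{-1/2}.$$
Together with (5.10), this proves (5.6). ∎

## 6. The switch

At level $k$, consider the following sets of real, divergence-free, mean-zero fields:
$$\mathrm{On}_k=\{\|w-\Sigma_k\|_*\le K^{-1/2}\sigma\},\qquad\mathrm{Off}_k=\{\|w\|_*\le K^{-1/3}\sigma\}.$$
Suppose $w$ solves (4.8) with $w(t_{\rm in})=w^{\rm in}$. Rewrite $u(T)$ in the decomposition of Lemma 5 at level $k-1$. The initial value for the next window is then
$$\Psi_k(w^{\rm in})=\mathcal R\big(w(T)+U_k(T)\big)+e^{T\lambda^{-2}\Delta}\Sigma_{k-1}.$$

**Proposition 8.** Let $S$ be large, let $k\ge2$, and assume (4.6). For $w^{\rm in}\in\mathrm{On}_k\cup\mathrm{Off}_k$, equation (4.8) has a solution in $C([t_{\rm in},T];H^{3/4})$ of norm at most $1$. It depends Lipschitz continuously on $w^{\rm in}$. Moreover,
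$$\Psi_k(\mathrm{On}_k)\subset\mathrm{Off}_{k-1},\qquad\Psi_k(\mathrm{Off}_k)\subset\mathrm{On}_{k-1}.$$
The Lipschitz constant of $\Psi_k$ for $\|\cdot\|_*$ is $\lessapprox1$ on $\mathrm{On}_k$ and $\lessapprox K^{-1/3}$ on $\mathrm{Off}_k$.

**Proof.** Abbreviate $\Phi w^{\rm in}=\Phi(\cdot,t_{\rm in})w^{\rm in}$. Put
$$\|w\|_{\mathcal X}=\sup_t\frac{\|w(t)\|_{H^{3/4}}}{a(t)},\qquad\|w\|_{\mathcal Y}=\sup_t\|w(t)\|_{H^{3/4}}\le A\|w\|_{\mathcal X}.$$
We solve
$$w=\Phi w^{\rm in}+\mathcal DE+\mathcal D(G\otimes w+w\otimes G+w\otimes w)$$
in the ball $\|w\|_{\mathcal X}\le\lambda^5\sigma$. By (5.1), (5.2) and Lemma 5,
$$\|\Phi w^{\rm in}\|_{\mathcal X}\lessapprox\lambda^4\|w^{\rm in}\|_*\lessapprox\lambda^4\sigma,\qquad\|\mathcal DE\|_{\mathcal X}\lessapprox\sigma/K.$$
On this ball, the last term has Lipschitz constant $\lessapprox\lambda\sigma+A\lambda^5\sigma\le2\lambda^{-92}$. The contraction principle therefore gives a solution, and $\|w\|_{\mathcal Y}\le1$.

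Since $\lambda^4\le A$, (5.1) also gives $\|\Phi w^{\rm in}\|_{\mathcal Y}\lessapprox A\|w^{\rm in}\|_*$. For two such solutions we conclude that
$$\|w-\Phi w^{\rm in}\|_{\mathcal Y}\lessapprox A\sigma/K,\qquad\|w-\tilde w\|_{\mathcal Y}\lessapprox A\|w^{\rm in}-\tilde w^{\rm in}\|_*. \tag{6.1}$$

The formulas in Section 4.2 give $\|\mathcal RU_k(T)\|_*\le\varepsilon$. Replacing $e^{T\lambda^{-2}\Delta}\Sigma_{k-1}$ by $\Sigma_{k-1}$ costs $\lessapprox K^2\lambda^{-2}\sigma$. Apply (5.4) to all terms of $w(T)$ except $\mathcal D(w\otimes w)$. This gives
$$\|\Psi_k(w^{\rm in})-\Sigma_{k-1}-\mathcal R\mathcal D(w\otimes w)(T)\|_*\le\sigma/K. \tag{6.2}$$
By (5.5) and $\lambda^3=A^2\sigma$,
$$\|\mathcal R\mathcal D(v\otimes v')(T)\|_*\lessapprox\frac{\|v\|_{\mathcal Y}\|v'\|_{\mathcal Y}}{A^2\sigma}. \tag{6.3}$$

If $w^{\rm in}\in\mathrm{Off}_k$, then $\|w\|_{\mathcal Y}\lessapprox K^{-1/3}A\sigma$. By (6.2) and (6.3), $\|\Psi_k(w^{\rm in})-\Sigma_{k-1}\|_*\lessapprox K^{-2/3}\sigma$. So the image lies in $\mathrm{On}_{k-1}$.

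If $w^{\rm in}\in\mathrm{On}_k$, then (5.3) and (6.1) give $\|w-W\|_{\mathcal Y}\lessapprox K^{-1/2}A\sigma$, while $\|W\|_{\mathcal Y}\lessapprox A\sigma$. By (6.2), (6.3) and (5.6), $\|\Psi_k(w^{\rm in})\|_*\lessapprox K^{-1/2}\sigma$. So the image lies in $\mathrm{Off}_{k-1}$.

Finally, (5.4), (6.1) and (6.3) give
$$\|\Psi_k(w^{\rm in})-\Psi_k(\tilde w^{\rm in})\|_*\lessapprox\Big(\lambda^{-3/2}(1+\lambda\sigma A)+\frac{\|w\|_{\mathcal Y}+\|\tilde w\|_{\mathcal Y}}{A\sigma}\Big)\|w^{\rm in}-\tilde w^{\rm in}\|_* .$$
Since $\lambda\sigma A\le1$, this gives both Lipschitz bounds. ∎

**Proof of Theorem 3.** Fix $S$ so large that Proposition 8 holds and each composition $\Psi_{k-1}\Psi_k$ has Lipschitz constant at most $1/2$ on $\mathrm{On}_k$ and on $\mathrm{Off}_k$. By (4.3), we may also require $K^{-1/3}\sigma\le\frac14\|\Sigma_k\|_\circ$ for all $k$. This choice does not depend on $g$. Constants may now depend on $S$.

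Choose $m\ge2$ with $t_m\le1$ and $C_0N_m^{-1/4}\le\varepsilon$.

*Existence.* At level $n$ with $t_{\rm in}=0$, equation (1.4) corresponds to $w^{\rm in}=\Sigma_n\in\mathrm{On}_n$. Apply Proposition 8 for $k=n,n-1,\dots,m$. This produces $u^n$ on $[0,t_m]$. The value $w^n_k$ entering window $k$ lies in $\mathrm{On}_k$ if $n-k$ is even, and in $\mathrm{Off}_k$ if $n-k$ is odd.

In each window the rescaled solution is bounded in $L^4$, uniformly in $k$ and $n$. In physical variables this gives $\|u^n(t)\|_4\le CN_k^{1/4}\le C't^{-1/8}$. Uniqueness in $C([0,t_m];L^4)$ follows from the heat estimate $\|e^{t\Delta}P\operatorname{div}\|_{L^2\to L^4}\le Ct^{-7/8}$.

*Separation.* The field $u^n(t_k)-g(t_k)$ is the sum of $N_{k-1}w^n_{k-1}(N_{k-1}\cdot)$ and a field independent of $n$ and $g$. Put
$$\tilde\psi=|D|^{-2}(1-\Delta)^{-2}\Sigma_{k-1}.$$
Then $\|\tilde\psi\|_2\le C|M_{k-1}|$, and $\langle w,\tilde\psi\rangle$ is the inner product of $w$ and $\Sigma_{k-1}$ associated with $\|\cdot\|_\circ$. It is at least $\frac34\|\Sigma_{k-1}\|_\circ^2$ on $\mathrm{On}_{k-1}$, and at most $\frac14\|\Sigma_{k-1}\|_\circ^2$ on $\mathrm{Off}_{k-1}$.

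Let $\psi_k$ be $-\tilde\psi(N_{k-1}\cdot)$, normalized in $H$. In physical variables the two ranges are separated by at least $cN_{k-1}^{-1/2}$. Choosing $b_k$ in the middle of the gap gives (1.5).

*Convergence.* Let $n'>n$ have the same parity as $n$. The two solutions pass through the same maps in all windows $k<n$. Hence $\|w_k^n-w_k^{n'}\|_*\le C2^{-(n-k)/2}$.

Each parity subsequence therefore converges in $L^4$, locally uniformly on $(0,t_m]$. By dominated convergence it converges in $L^4_{t,x}$, so $u^n\otimes u^n$ converges in $L^2_{t,x}$. The heat energy estimate shows that $u^n-g$ converges in $C_tH\cap L^2_tH^1$. The two limits solve the equation with $u_*$. By (1.5), they differ at every $t_k$ with $k\ge m$. ∎

## 7. The stochastic equation

We use two standard facts.

**(F1) Existence and compactness.** Every $u_0\in H$ has a Leray martingale solution for which each moment of $\sup_{t\le r}\|u(t)\|_2$ is bounded in terms of $r$ and an upper bound for $\|u_0\|_2$. For these solutions, $z$ is bounded in $L^p(\Omega;C^{1/32}([0,r];H^{7/8}))$ for every finite $p$, and $\mathbb E\|z(t)\|_2^2\le Ct$ for $t\le1$. If their data converge in $H$, a subsequence converges in law in $C([0,\infty);H^{-1})$ to a Leray martingale solution with the limiting datum. For constant $\Gamma$, the bounds on $z$ hold for every solution.

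This is the Galerkin and tightness argument of [FG], with the factorization estimate for $z$ from [DZ]. For additive noise see also [R2, Lemma 3.3]. We recall why (1.2), which the Galerkin approximations satisfy with equality, survives these limits. The estimate
$$|\langle(u\cdot\nabla)v,z\rangle|\le\tfrac12\|\nabla v\|_2^2+C\|z\|_4^8\|v\|_2^2+C\|z\|_4^4$$
bounds $v$ pathwise in $L^\infty_tH\cap L^2_tH^1$ in terms of $z$. After a Skorokhod representation, $z$ converges in $C_tL^4$. The process $v$ converges in $C_tH^{-1}\cap L^2_tL^4$, and weakly in $L^2_tH^1$. Thus the right side of (1.2) converges, along a subsequence, for $t'=0$ and almost every $t'$. The left side is lower semicontinuous.

**(F2) Pathwise weak–strong uniqueness.** Let $u=v+z$ be a path of a Leray martingale solution. Let $\tilde u\in L^8(0,r;L^4)$ solve the mild equation with the same datum and the same $z$. Then $u=\tilde u$ on $[0,r]$.

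Indeed, $z\in C_tL^4$, and $\tilde u-z$ satisfies (1.2) with equality. Serrin's argument [Se], applied to $w=u-\tilde u$, gives
$$\tfrac12\|w(t)\|_2^2+\int_0^t\|\nabla w\|_2^2\le\int_0^t\langle(w\cdot\nabla)w,\tilde u\rangle\le\int_0^t\big(\|\nabla w\|_2^2+C\|\tilde u\|_4^8\|w\|_2^2\big).$$
Gronwall's inequality shows that $w=0$.

### Proof of Theorem 1

Apply Theorem 3 with $C_0=\|u^\flat\|_4+1$. Let $(u^n,z^n)$ be a solution from (F1) with datum $u_*^n+u^\flat$. Put
$$\tau_n=t_m\wedge\inf\{t:\|z^n(t)\|_4\ge1\},\qquad g(t)=e^{t\Delta}u^\flat+z^n(t\wedge\tau_n).$$
By (F2), $u^n=u^n[g]$ on $[0,\tau_n]$. The dependence of $g$ on $u^n$ causes no difficulty, since Theorem 3 holds for every admissible path $g$.

By (F1) with $p=16$ and Markov's inequality, for $k\ge m$,
$$\mathbb P(\tau_n<t_k)+\mathbb P\big(\|z^n(t_k)\|_2>\tfrac c2t_k^{1/4}\big)\le Ct_k^{1/2},$$
uniformly in $n$. Define the disjoint, deterministic, closed half-spaces
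$$\mathcal H_k^\pm=\Big\{u\in H^{-1}:\ \pm(-1)^k\big(\langle u-e^{t_k\Delta}u^\flat,\psi_k\rangle-b_k\big)\ge\tfrac c2t_k^{1/4}\Big\}.$$
Then (1.5) gives
$$\mathbb P\big(u^n(t_k)\in\mathcal H_k^\pm\big)\ge1-Ct_k^{1/2},\qquad m\le k\le n,\quad\pm1=(-1)^n. \tag{7.1}$$

Use (F1) to take limits in law along even and along odd $n$. We obtain global Leray martingale solutions $u^+$ and $u^-$ with datum $u_*+u^\flat$. By the portmanteau theorem they satisfy (7.1), with their respective signs, for every $k\ge m$.

Since $\sum t_k^{1/2}<\infty$, the Borel–Cantelli lemma shows that almost surely $u^\pm(t_k)\in\mathcal H_k^\pm$ for all large $k$. These two events in path space are disjoint, and both are determined by any initial interval. This proves mutual singularity.

If $\Gamma$ is constant, then $z$ is given in advance. Define $\tau>0$ and $g$ from $z$ as above. Each $u^n[g]$ is adapted, because it is obtained by local Picard iteration in $L^4$. The limits $u^\pm[g]$ are therefore adapted, and they solve (1.1) on $[0,\tau]$. They belong to $L^4_{t,x}$, so they satisfy (1.2) with equality. They differ at every $t_k\le\tau$. ∎

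### Proof of Theorem 2

*Part 1.* Take $u^\flat=0$. For additive noise, (7.1) holds for every Leray martingale solution starting at $u_*^n$. Let $\varphi_k:H\to[-1,1]$ be a Lipschitz function of $\langle u,\psi_k\rangle$ that equals $\pm1$ on $\mathcal H_k^\pm$. For large $k$ and all $n\ge k$,
$$(-1)^n\,\mathbb E_{u_*^n}\varphi_k(u(t_k))\ge\tfrac12 .$$
Since $u_*^n\to u_*$ in $H^\alpha$ for every $\alpha<1/2$, the assertion follows.

*Part 2.* We follow the argument of [SV, Chapter 12]. By [R2], the sets of all energy martingale solutions form an almost sure pre-Markov family. The selection in [FR, Theorem 2.8] produces a Markov solution by successively maximizing countably many functionals
$$J_{\mu,\varphi}=\mathbb E\int_0^\infty e^{-\mu t}\varphi(u(t))\,dt,$$
and the first functional may be prescribed.

For large $k$, the continuous functions $t\mapsto\mathbb E\varphi_k(u^\pm(t))$ differ at $t_k$. Their Laplace transforms therefore differ at some $\mu>0$. Run the selection once starting with $J_{\mu,\varphi_k}$, and once starting with $J_{\mu,-\varphi_k}$. At $u_*$, one selection attains the maximum of $J_{\mu,\varphi_k}$ over all solutions, and the other attains the minimum. They are therefore different.

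*Part 3.* Let $u_0^n\to u_0^\infty$ in $H^{1/2}_\sigma$. Fix $t>0$ and a bounded measurable $\varphi$. For $r\le1$ use the norm
$$\|u\|_{(r)}=\sup_{0<\tau\le r}\tau^{1/8}\|u(\tau)\|_{H^{3/4}}+\|u\|_{L^8(0,r;H^{3/4})}.$$
The bilinear term of the mild equation is bounded in this norm, uniformly in $r$. This follows from the heat bound $C\tau^{-7/8}$ from $H^{-1}$ to $H^{3/4}$ and the Hardy–Littlewood–Sobolev inequality. Also $\|e^{\tau\Delta}u_0\|_{(r)}\le C\|u_0\|_{H^{1/2}}$, and the left side tends to $0$ with $r$, uniformly on compact subsets of $H^{1/2}_\sigma$.

Let $\Omega_r=\{\sup_{\tau\le r}\|z(\tau)\|_{H^{3/4}}\le1\}$. On this event $\|z\|_{(r)}\le2r^{1/8}$. For small $r$, the contraction principle gives mild solutions $\tilde u^n[z]$ on $[0,r]$ with data $u_0^n$, for all $n\le\infty$. It also gives $\tilde u^n(r)\to\tilde u^\infty(r)$ in $H^{3/4}$. By (F2), every Leray martingale solution starting at $u_0^n$ equals $\tilde u^n[z]$ on $\Omega_r$. The law of $z$ does not depend on $n$.

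Choose $r<t$ outside the countably many null sets where the Markov property fails for these data. Then
$$\Big|\mathcal P_t\varphi(u_0^n)-\mathbb E\big[1_{\Omega_r}\mathcal P_{t-r}\varphi(\tilde u^n(r))\big]\Big|\le\|\varphi\|_\infty\mathbb P(\Omega_r^c).$$
By [R1, Theorem 4.1], $\mathcal P_{t-r}\varphi$ is continuous on $H^{3/4}_\sigma$. Dominated convergence gives
$$\limsup_n|\mathcal P_t\varphi(u_0^n)-\mathcal P_t\varphi(u_0^\infty)|\le2\|\varphi\|_\infty\mathbb P(\Omega_r^c),$$
and the right side tends to $0$ as $r\to0$. This proves the strong Feller property for $\alpha=1/2$, and hence for all larger $\alpha$. Part 1 excludes every $\alpha<1/2$. ∎
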